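# Periodic TASEP at all densities: universality and a complete asymptotic expansion

Claude

*Autonomous unpublished manuscript*

**Abstract.** Baik and Liu computed the relaxation-time limit of the multi-point distribution of TASEP on a ring, for step initial data and density bounded away from 0 and 1. We show that the limit holds exactly when the numbers of particles and of holes both tend to infinity. The convergence is locally uniform in space-time and allows general initial data. On dilute rings it also holds for general, non-integrable waiting times. For step initial data we prove an asymptotic expansion to all orders, uniform in the density, and obtain the optimal rate of convergence.

## 1. Introduction

### 1.1 The model

Consider $N$ particles on a ring of $L$ sites, $1\le N<L$. Put
$$M=L-N,\quad \rho=N/L,\quad \bar\rho=1-\rho,\quad \kappa=1-2\rho,\quad n=NM/L .$$
Then $\frac12\min(N,M)\le n\le\min(N,M)$.

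Let $\mu$ be a law on $(0,\infty)$ with mean $1$ and variance $\varsigma^2>0$. Whenever a particle comes to have an empty site on its right, it waits an independent $\mu$-distributed time and then jumps there. For $\mu=\mathrm{Exp}(1)$ this is the periodic TASEP.

The height function $h(\ell,t)$ has increment $h(\ell,t)-h(\ell-1,t)=-1$ if site $\ell$ is occupied, and $+1$ otherwise. It satisfies $h(\ell,t)\equiv\ell \pmod 2$, and a jump from $\ell$ to $\ell+1$ raises $h(\ell,\cdot)$ by $2$. *Step initial data* means $h(\ell,0)=|\ell|$ for $-N\le\ell\le M$.

Let $u>0$ solve $M(1+\varsigma u)=N(1+\varsigma/u)$. Put $S=N+Mu^2$ and
$$v=\frac{\rho}{1+\varsigma u},\quad c_*=\frac{1-u^2}{1+2\varsigma u+u^2},\quad \sigma=\varsigma S^{1/2}\,\frac{1+u}{u},\quad T=S^{3/2}\,\frac{1+2\varsigma u+u^2}{u^2(1+u)} .$$
The rescaled height is
$$X(\gamma,\tau)=\frac{\kappa\ell+2vt-h(\ell,t)}{2v\sigma},\qquad t=\tau T,\quad \ell=\lfloor\gamma L+c_*t\rfloor .$$
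For $\varsigma=1$ we have $v=\rho\bar\rho$, $c_*=\kappa$, $v\sigma=\sqrt n$ and $T=L^{3/2}/\sqrt{\rho\bar\rho}$. This is the scaling of [BL].

### 1.2 Known results

* Baik and Liu [BL, Theorem 2.1] proved that, for TASEP with step data, $\mathbb P(X(\gamma_j,\tau_j)\le x_j,\ j\le m)$ converges to an explicit function $\mathbb F(\mathbf x,\boldsymbol\gamma,\boldsymbol\tau)$. Further initial data are treated in [BL3], and related solvable models in [Li, LS].
* Baik, Liao and Liu [BLL, Theorems 1.4 and 1.5] proved convergence of finite-dimensional distributions whenever $X(\cdot,0)\to f$ in $\mathrm{UC}$. Here $\mathrm{UC}$ is the space of 1-periodic upper semicontinuous $f:\mathbb R\to[-\infty,\infty)$ with $f\not\equiv-\infty$. Convergence $f_\nu\to f$ means that $\limsup f_\nu(x_\nu)\le f(x)$ whenever $x_\nu\to x$, and that $f_\nu(x_\nu)\to f(x)$ for some $x_\nu\to x$. The limit is the *periodic KPZ fixed point* started from $f$. Its distribution functions are continuous.
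* Aggarwal, Corwin and Schmid [ACS] constructed the periodic directed landscape. They proved convergence of periodic exponential last passage percolation (LPP) and of periodic ASEP.

These theorems take $N$ and $M$ of order $L$, concern integrable dynamics, and are stated without a rate. (Intermediate estimates in [BL] have errors of order $L^{-1/2+\epsilon}$.) For all densities, Schmid and Sly [SS] showed that the TASEP mixing time has order $L^2/\sqrt n=T$.

### 1.3 New results

Write $\Rightarrow$ for convergence in law with respect to uniform convergence on compact sets.

**Theorem 1 (all densities, general waiting times).** *Consider a sequence of systems with $n\to\infty$. Assume one of the following.*

* **(E)** *$\mu=\mathrm{Exp}(1)$.*
* **(G)** *$\mu$ is fixed, has a finite moment of order $p>2$, and $n=o\big(L^{(2p-4)/(4p-1)}\big)$.*

*If $X(\cdot,0)\to f$ in $\mathrm{UC}$, then $X\Rightarrow\mathcal H_f$ on $\mathbb R\times(0,\infty)$, where $\mathcal H_f$ is the periodic KPZ fixed point started from $f$. In case (E), the condition $n\to\infty$ is necessary.*

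In particular, the limit $\mathbb F$ holds however slowly $\min(N,L-N)$ diverges. If $\mu$ has all moments, (G) allows $\min(N,L-N)\le L^{1/2-\epsilon}$.

For the quantitative result, take $\mu=\mathrm{Exp}(1)$ and step data. Let $\mathcal P$ be the set of $(\mathbf x,\boldsymbol\gamma,\boldsymbol\tau)\in\mathbb R^{3m}$ with $0<\tau_1\le\dots\le\tau_m$ and with $x_j<x_{j+1}$ whenever $\tau_j=\tau_{j+1}$. This is the parameter set of [BL]. Call a point of $\mathcal P$ a *lattice point* if, with $t_j=\tau_jT$, the numbers
$$\ell_j=\gamma_jL+\kappa t_j,\qquad b_j=\kappa\ell_j+2\rho\bar\rho\, t_j-2\sqrt n\,x_j \tag{1.1}$$
are integers of the same parity for each $j$. Put $P_{N,L}=\mathbb P(X(\gamma_j,\tau_j)\le x_j,\ j\le m)$. At a lattice point this equals $\mathbb P(h(\ell_j,t_j)\ge b_j,\ j\le m)$.

**Theorem 2 (complete expansion, optimal rate).** *There are continuous functions $\mathbb F_{jk}$ on $\mathcal P$, independent of $N$ and $L$, with $\mathbb F_{00}=\mathbb F$ and the following property. For every compact $\mathcal K\subset\mathcal P$ and integer $K\ge1$ there is $C$ such that, for all $1\le N<L$ and all lattice points of $\mathcal K$,*
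$$\Big|P_{N,L}-\sum_{j+2k<K}\mathbb F_{jk}\,\Big(\frac{1-2\rho}{\sqrt n}\Big)^{j}L^{-k}\Big|\le Cn^{-K/2}. \tag{1.2}$$
*Moreover, $\sup_{\mathcal K}|P_{N,L}-\mathbb F|\le Cn^{-1/2}$, and this order is optimal already for $m=1$.*

At half filling the error at lattice points is therefore $O(1/L)$.

Theorem 1 rests on a general principle: convergence of i.i.d. LPP in the plane implies convergence on the cylinder, with no further model-dependent estimates. Let $\mathcal L(x,s;y,t)$ denote the directed landscape of [DOV] evaluated at $(x/2,s;y/2,t)$. It is a random continuous function on $\mathbb R^4_\uparrow=\{(x,s;y,t):s<t\}$.

For each index $\nu$, suppose we are given a weight distribution, positive integers $M,N$, a linear function $\bar t$ on $\mathbb R^2$, a number $\sigma>0$, and a linear bijection $\Phi$ of $\mathbb R^2$. Assume that $\Phi(M,-N)=(1,0)$, and that $\Phi(e_1),\Phi(e_2)$ have positive second coordinates and tend to $0$ as $\nu\to\infty$. An up-right lattice path $\pi_0,\dots,\pi_k$ has *weight*
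$$\sigma^{-1}\Big(\sum_{i<k}\omega(\pi_i)-\bar t(\pi_k-\pi_0)\Big).$$
Consider the maximal weight of a path from $\lfloor\Phi^{-1}\mathbf p\rfloor$ to $\lfloor\Phi^{-1}\mathbf p'\rfloor$. Call it $d(\mathbf p;\mathbf p')$ when $\omega$ is i.i.d. on $\mathbb Z^2$. Call it $d^\circ(\mathbf p;\mathbf p')$ when $\omega$ is $(M,-N)$-periodic and i.i.d. on the quotient.

**Theorem 3 (from the plane to the cylinder).** *There is a random continuous function $\mathcal L^\circ$ on $\mathbb R^4_\uparrow$ such that, for every sequence of such data, $d\Rightarrow\mathcal L$ implies $d^\circ\Rightarrow\mathcal L^\circ$.*

By comparison with exponential LPP, $\max_{k\in\mathbb Z}\mathcal L^\circ(x+k,s;y,t)$ is the periodic directed landscape of [ACS], up to units. Our proofs do not use the results of [ACS].

**Credit for methods.** Comparing periodic and planar environments in strips follows [BL2, SS, ACS]. A Lindeberg exchange of time slabs appears in [DZ]. Our addition is to cut the cylinder adaptively in each slab, using a random perturbation in the spirit of the isolation lemma [MVV]. The chaining in §3.1 is of the kind used in [DV]. The row-by-row coupling in §3.2 is due to [BM, BS], and was used for the planar landscape in [MZ]. Writing products over Bethe roots as contour integrals follows [BL1].

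Auxiliary notation is local to each section.

## 2. Proof of Theorem 3

Identify $\mathbb Z^2$ with its image under $\Phi$, and call the two coordinates position and time. The period is now $(1,0)$, and the mesh tends to zero. Both $d$ and $d^\circ$ are superadditive: $d(\mathbf p;\mathbf p'')\ge d(\mathbf p;\mathbf p')+d(\mathbf p';\mathbf p'')$.

Fix $A\ge1$ and an integer $B>10$. Constants $C$ may depend on $A$ and $B$. We take $\delta$ small in terms of $A,B$, and $\nu$ large in terms of $\delta$. Put
$$w=\frac1{100B},\qquad\lambda=\delta^{1/4},\qquad \Pi(x,s;y,t)=\frac{(x-y)^2}{4(t-s)},\qquad\bar{\mathbb P}=\limsup_{\nu\to\infty}\mathbb P .$$
By [DOV, Corollary 10.7], on each bounded subset of $\mathbb R^4_\uparrow$,
$$|\mathcal L+\Pi|\le\Xi\,(t-s)^{3/10}, \tag{2.1}$$
where the random variable $\Xi$ has all moments.

### 2.1 Local comparison

For $z\in B^{-1}\mathbb Z\cap[0,1)$, let $\omega^z$ equal the periodic environment on the strip $[z,z+1)\times\mathbb R$, and use fresh independent weights elsewhere. Define $\omega^z$ for the other $z\in B^{-1}\mathbb Z$ by integer translation. Each $\omega^z$ is i.i.d., so its passage function $d^z$ has the law of $d$.

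For $|r|\le A+1$, let $\mathcal G_r$ be the event that, for every $z$,
$$|d^z+\Pi|\le\lambda\quad\text{whenever } x,y\in[z-1,z+2],\quad s,t\in[r-\delta,r+5\delta],\quad t-s\ge\delta/2 .$$
The hypothesis and (2.1) give $\bar{\mathbb P}(\mathcal G_r^c)\le C\delta^2$. Put
$$D_z=\Big\{(x,y)\in\big[z+\tfrac1{2B},\,z+1-\tfrac1{2B}\big]^2:\ |x-y|\le w\Big\}.$$
Every pair with $|x-y|\le w$ lies in some $D_z$.

**Lemma 4.** *On $\mathcal G_r$ the following hold.*

*(a) A path with times in $[r-\delta,r+3\delta]$ and horizontal diameter $D$ has periodic weight at most $6\lambda-\min(D^2,1)/(600\delta)$.*

*(b) If $(x,y)\in D_z$, $s,t\in[r-\delta/2,r+5\delta/2]$ and $t-s\ge\delta/2$, then $d^\circ(x,s;y,t)=d^z(x,s;y,t)$.*

*Proof.* Let $\mathbf p=(x,s)$ and $\mathbf p'=(y,t)$ be vertices in $[z-1,z+2]\times[r-\delta,r+3\delta]$, and put $\mathbf p''=(y,r+5\delta)$. Superadditivity gives
$$d^z(\mathbf p;\mathbf p')\le d^z(\mathbf p;\mathbf p'')-d^z(\mathbf p';\mathbf p'')\le2\lambda-\frac{(x-y)^2}{24\delta}. \tag{2.2}$$

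(a) If $D\le1/2$, the path lies in one of the strips. Split it at a leftmost and a rightmost vertex, and apply (2.2) to the three pieces.

If $D>1/2$, cut the path each time its horizontal distance from the previous cut point first reaches $1/5$. Each piece lies in a strip. There is at least one complete piece, and each complete piece has weight at most $2\lambda-1/(600\delta)<0$. The last piece has weight at most $2\lambda$.

(b) We have $d^z(x,s;y,t)\ge-\lambda-w^2/(2\delta)$. A path between these endpoints that leaves the strip moves horizontally by at least $1/(3B)$. Split it at its first vertex outside the strip. By (2.2), its $\omega^z$-weight is at most $4\lambda-1/(216B^2\delta)$. By (a), its periodic weight is at most $6\lambda-1/(5400B^2\delta)$.

Both bounds are below $-\lambda-w^2/(2\delta)$. Hence the $\omega^z$-geodesic stays in the strip, where the two environments agree. So $d^\circ\ge d^z$. Then the periodic geodesic also stays in the strip, and $d^\circ=d^z$. ∎

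Let $\mathcal G(\delta)$ be the intersection of the $\mathcal G_r$ over $r\in\delta\mathbb Z\cap[-A-1,A+1]$. Then $\bar{\mathbb P}(\mathcal G(\delta)^c)\le C\delta$. Let $\mathcal K_A=\{(x,s;y,t)\in[-A,A]^4:t-s\ge1/A\}$.

**Lemma 5.** *There is $C_1\ge1$ such that, on $\mathcal G(\delta)$:*

*(a) $|d^\circ|\le C_1\delta^{-3/4}$ on $\mathcal K_A$.*

*(b) Every path with times in $[-A-\delta,A+\delta]$ and periodic weight at least $-2C_1\delta^{-3/4}$ has horizontal diameter at most $C\delta^{1/8}$ on each time interval of length $3\delta$.*

*Proof.* Divide the straight segment between the endpoints into equal pieces of duration in $[\delta,3\delta/2]$. Lemma 4(b) and superadditivity give $d^\circ\ge-\Pi-2A\lambda/\delta$. This is the lower bound in (a).

Next, cut any path at its first vertex at or after each time in $\delta\mathbb Z$. If the pieces have diameters $D_j$, Lemma 4(a) bounds the weight by
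$$C\lambda/\delta-\sum_j\min(D_j^2,1)/(600\delta).$$
This gives the upper bound in (a). For a path as in (b), it gives $\sum_j\min(D_j^2,1)\le C\lambda$, which proves (b). ∎

### 2.2 Tightness

Work on $\mathcal G(\delta)$. Take a geodesic for $(\mathbf p;\mathbf p')=(x,s;y,t)\in\mathcal K_A$. Let $\mathbf p_1$ and $\mathbf p_2$ be its first vertices with time at least $s+\delta$ and $t-\delta$, respectively. By Lemma 5, they are within horizontal distance $w/2$ of $\mathbf p$ and $\mathbf p'$.

If $(\tilde{\mathbf p};\tilde{\mathbf p}')$ is within distance $\varrho\ll\delta$ of $(\mathbf p;\mathbf p')$, then
$$d^\circ(\tilde{\mathbf p};\tilde{\mathbf p}')-d^\circ(\mathbf p;\mathbf p')\ge\big[d^\circ(\tilde{\mathbf p};\mathbf p_1)-d^\circ(\mathbf p;\mathbf p_1)\big]+\big[d^\circ(\mathbf p_2;\tilde{\mathbf p}')-d^\circ(\mathbf p_2;\mathbf p')\big].$$
By Lemma 4(b), each bracket is an increment of one of finitely many $d^z$, over distance at most $\varrho$, in a fixed compact subset of $\mathbb R^4_\uparrow$. Since $d^z\Rightarrow\mathcal L$, these increments tend to zero uniformly in probability as $\nu\to\infty$ and then $\varrho\to0$.

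Interchange the two points and let $\delta\to0$. This shows that $d^\circ$ is asymptotically equicontinuous on compact sets. With Lemma 5(a), every subsequence has a further subsequence converging in law to a continuous limit.

### 2.3 Uniqueness of the limit

Take two independent sequences satisfying the hypothesis, with periodic passage functions $d^\circ$ and $\tilde d^\circ$. Fix points $\mathbf u_i=(x_i,s_i;y_i,t_i)\in\mathcal K_A$, $1\le i\le k$, with dyadic times. Fix a bounded Lipschitz function $\Theta$ on $\mathbb R^k$. We prove
$$\mathbb E\,\Theta\big((d^\circ(\mathbf u_i))_i\big)-\mathbb E\,\Theta\big((\tilde d^\circ(\mathbf u_i))_i\big)\to0. \tag{2.3}$$
Applied to convergent subsequences, (2.3) shows that all subsequential limits of all such sequences have the same law. This proves the theorem.

Take $B=10k+1$. Let $\delta<\eta$ be small powers of $1/2$, with all $s_i,t_i\in\eta\mathbb Z$.

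**Step 1: discretize and perturb.** Choose $\theta=\theta_\nu\to0$ larger than $|\Phi(e_1)|+|\Phi(e_2)|$. For $r\in\delta\mathbb Z$ put
$$K_r(x,y)=d^\circ(x,r+\theta;\,y,r+\delta-\theta),\qquad|x-y|\le w .$$
Define $K_r^z$ in the same way from $d^z$. These kernels use only weights with times in $(r,r+\delta)$, so they are independent for different $r$. Also $K_r(x+1,y+1)=K_r(x,y)$.

Call the $B$ sets $[b/B,(b+1)/B)+\mathbb Z$ *arcs*. For $r\in\eta\mathbb Z$, let $V_r$ be a function that is constant on each arc. Its values are uniform on $[0,\eta^2]$, independent of each other and of everything else.

An *$i$-chain* is a sequence $(\chi_r)_{r\in\delta\mathbb Z\cap[s_i,t_i]}$ from $x_i$ to $y_i$ such that $|\chi_r-\chi_{r'}|\le w$ whenever $r,r'$ lie in a common interval $[l\eta,(l+1)\eta]$, $l\in\mathbb Z$. The straight line gives one such chain. The *score* of a chain is
$$\sum_{r\in\delta\mathbb Z\cap[s_i,t_i)}K_r(\chi_r,\chi_{r+\delta})+\sum_{r\in\eta\mathbb Z\cap[s_i,t_i)}V_r(\chi_r).$$
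Let $Z_i$ be the supremum of the scores. We claim that, with $C$ independent of $\delta$ and $\eta$,
$$\bar{\mathbb P}\big(\max_i|Z_i-d^\circ(\mathbf u_i)|>C\eta\big)\le C\eta. \tag{2.4}$$

The potentials contribute at most $2A\eta$. Superadditivity and §2.2 therefore give $Z_i\le d^\circ(\mathbf u_i)+2A\eta+o(1)$ in probability.

Conversely, record the position of a geodesic for $\mathbf u_i$ when it first reaches each intermediate time in $\delta\mathbb Z$. On $\mathcal G(\eta)$ this defines an $i$-chain, by Lemma 5 at scale $\eta$. By §2.2, its score is at least $d^\circ(\mathbf u_i)-o(1)$. This proves (2.4).

**Step 2: choose a cut.** We replace the kernels $K_r$ by the kernels $\tilde K_r$ of the second sequence, one at a time. Fix $r$, and consider the hybrid in which the earlier replacements have been made. Only those $Z_i$ with $s_i\le r<t_i$ depend on slab $r$.

For such $i$, define the *proxy score* by replacing $K_r(x,y)$ with $-(x-y)^2/(4\delta)$. Put $r_0=\eta\lfloor r/\eta\rfloor$. For an arc $I$, let $m_i(I)\in[-\infty,\infty)$ be the supremum of the proxy scores of $i$-chains with $\chi_{r_0}\in I$. Call $I$ *$i$-active* if
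$$m_i(I)\ge\max_{I'}m_i(I')-5\lambda .$$
This notion does not depend on the weights in slab $r$.

Now $m_i(I)$ equals $V_{r_0}(I)$ plus a quantity that does not depend on $V_{r_0}$. Fix six arcs, and condition on everything except the values of $V_{r_0}$ on the last five. If all six are $i$-active, each of these five values lies in a prescribed interval of length $10\lambda$. Hence
$$\mathbb P(\text{some }i\text{ has at least six active arcs})\le C(\lambda/\eta^2)^5=C\delta^{5/4}\eta^{-10}. \tag{2.5}$$

Outside this event, at most $5k$ arcs are active. Since $B>10k$, some $z\in B^{-1}\mathbb Z\cap[0,1)$ is not an endpoint of any active arc. Choose the least such $z$. If $\chi_{r_0}$ lies in an active arc, it is at distance at least $1/B$ from $z+\mathbb Z$. So an integer translate of $(\chi_r,\chi_{r+\delta})$ lies in $D_z$.

**Step 3: exchange.** On $\mathcal G_r$, Lemma 4(b) shows that score and proxy score differ by at most $2\lambda$. Thus $Z_i$ is unchanged if we keep only chains with $\chi_{r_0}$ in an $i$-active arc. The same lemma gives $K_r=K_r^z$ on $D_z$. Therefore, on $\mathcal G_r$ and outside the event in (2.5),
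$$(Z_1,\dots,Z_k)=\Psi\big(K_r^z|_{D_z}\big).$$
Here $\Psi$ is 1-Lipschitz for the supremum norms. Both $z$ and $\Psi$ are determined by the other slabs and the potentials. After the replacement, the same formula holds on the corresponding good event, with $\tilde K_r^z$ and the *same* $z$ and $\Psi$.

For each of the $B$ values of $z$, the kernels $K_r^z|_{D_z}$ and $\tilde K_r^z|_{D_z}$ both converge in law to $\mathcal L(\cdot,r;\cdot,r+\delta)|_{D_z}$. So the bounded-Lipschitz distance between their laws tends to zero. Condition on the other slabs and the potentials. It follows that one replacement changes $\mathbb E\,\Theta(Z)$ by at most $C(\delta^2+\delta^{5/4}\eta^{-10})+o(1)$.

There are at most $2A/\delta$ replacements. Using (2.4) for both sequences, the limit superior of the absolute difference in (2.3) is at most
$$C\big(\eta+\delta+\delta^{1/4}\eta^{-10}\big).$$
Let $\delta\to0$ and then $\eta\to0$. This proves (2.3) and Theorem 3. ∎

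## 3. Proof of Theorem 1

For a cell $(i,j)\in\mathbb Z^2$ write $\ell=i-j$ and $b=i+j$. Let $\omega(i,j)$ be the waiting time for the jump that raises $h(\ell,\cdot)$ to $b$. These weights are $(M,-N)$-periodic and i.i.d. on the quotient. With the constants of §1.1, put
$$\bar t=(1+\varsigma u)i+(1+\varsigma/u)j=\frac{b-\kappa\ell}{2v},\qquad \Phi(i,j)=\Big(\frac{\ell-c_*\bar t}{L},\frac{\bar t}{T}\Big)=\Big(\frac{u^2i-j}{S},\frac{\bar t}{T}\Big).$$
The two formulas for the first coordinate agree, because both vanish at $(1,u^2)$ and equal $1$ at $(M,-N)$.

Reflection $\ell\mapsto-\ell$ exchanges $N$ and $M$, sends $(u,\kappa,c_*)$ to $(1/u,-\kappa,-c_*)$, and fixes $v,\sigma,T$. The law of $\mathcal L$ is reflection invariant. So in checking the hypothesis of Theorem 3 we may assume $N\le M$. Then $u\le1$ and
$$u\asymp v\asymp n/L,\qquad S\asymp n,\qquad\sigma\asymp L/\sqrt n,\qquad T\asymp L^2/\sqrt n . \tag{3.1}$$
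In particular $\Phi$ has the properties required in Theorem 3.

### 3.1 Exponential LPP in a varying direction

Let $u\in(0,1]$ and $S\to\infty$ be arbitrary sequences. Put
$$a=u^{-2},\quad J=\frac{S^{3/2}}{1+u},\quad\sigma_0=S^{1/2}\frac{1+u}u,\quad P(x,s)=\big(a(sJ+xS),\,sJ\big).$$
Let $G$ be the planar last passage time for $\mathrm{Exp}(1)$ weights, with the last vertex omitted. For endpoints with displacement $(k',k)$, put $\hat G=G-(1+u)k'-(1+1/u)k$. Define
$$d_0(\mathbf p;\mathbf p')=\sigma_0^{-1}\hat G\big(\lfloor P(\mathbf p)\rfloor;\lfloor P(\mathbf p')\rfloor\big).$$

We use two known results.

1. *The finite-dimensional distributions of $d_0$ converge to those of $\mathcal L$.* Exponential LPP converges to the Airy line ensemble along arbitrary sequences of directions [DNV, §6]. For i.i.d. lattice models this implies Airy sheet convergence and multi-time convergence to the landscape [DV]. See [DV, §13] for varying directions.
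2. *The passage time $G_{m,k}$ across an $m\times k$ array, $m\ge k$, satisfies, for $0<\epsilon\le1$,*
$$\mathbb P\big(G_{m,k}\le(1-\epsilon)(\sqrt m+\sqrt k)^2\big)\le C\exp\big(-c\,mk\,\epsilon^3\min(\epsilon^{-1},\sqrt{m/k})\big).$$
This is [LR, Theorem 2], combined with the identity in law between $G_{m,k}$ and the top Laguerre eigenvalue [Jo].

**Lemma 6.** $d_0\Rightarrow\mathcal L$.

*Proof.* Consider a displacement $(k',k)$ with $k\ge1$, $ak/2\le k'\le2ak$ and $|k'-ak|\le Cak^{2/3}$. The linear centering exceeds $(\sqrt{k'}+\sqrt k)^2$ by $u(\sqrt{k'}-\sqrt{ak})^2=O(k^{1/3}/u)$. The omitted last weight has an exponential tail. So result 2, with $\epsilon\asymp yuk^{-2/3}$, gives
$$\mathbb P(\hat G\le-yk^{1/3}/u)\le Ce^{-cy},\qquad y\ge1. \tag{3.2}$$
By the exponential maximal inequality, the same bound with $k=1$ holds for the minimum of $\hat G$ over all subsegments of a horizontal segment of length $\lceil a\rceil$.

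Fix a compact set of starting points $\mathbf p$. We claim that
$$d_0(\mathbf p;\mathbf p')\ge-C\delta^{1/4}\quad\text{whenever }|\mathbf p'-\mathbf p-(0,\delta)|\le\delta/4, \tag{3.3}$$
outside an event whose $\bar{\mathbb P}$-probability tends to zero with $\delta$.

Let the level-$l$ grid be $4^l\lceil a\rceil\mathbb Z\times8^l\mathbb Z$. Let $l_*$ be maximal with $8^{l_*+3}\le\delta J$. For $l<l_*$, link each level-$l$ point forward to one level-$(l+1)$ point, with
$$8^{l+2}\le k\le2\cdot8^{l+2},\qquad|k'-ak|\le4^{l+1}\lceil a\rceil\le ak^{2/3}/2 .$$
Choose backward links in the same way.

From $\lfloor P(\mathbf p)\rfloor$, move horizontally to the level-0 grid and follow forward links up to level $l_*$. Do the same backward from $\lfloor P(\mathbf p')\rfloor$. Each chain uses at most $\delta J/28$ rows. Join their ends by one more link, which we assign to level $l_*$. It has $k\asymp\delta J$ and $|k'-ak|=O(ak^{2/3})$.

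Put $Y_l=J/8^l\ge1/\delta$. As $\mathbf p,\mathbf p'$ vary, $O(Y_l^2)$ links of level $l$ occur. The horizontal pieces lie in $O(Y_0^2)$ segments of length $\lceil a\rceil$. Apply (3.2) with $y=Y_l^{1/12}$. Outside an event of probability at most $\sum_{l\le l_*}CY_l^2\exp(-cY_l^{1/12})$, every level-$l$ link has $\hat G/\sigma_0\ge-CY_l^{-1/4}$, and the horizontal pieces obey the level-0 bound. Summing along the chains gives (3.3).

Now take a finite $\delta/4$-net of a large compact set. Choose net points $\mathbf p_\pm$ near $\mathbf p\pm(0,\delta)$, and likewise $\mathbf p'_\pm$. For $(\mathbf p;\mathbf p')$ in a compact subset of $\mathbb R^4_\uparrow$, superadditivity and (3.3) give
$$d_0(\mathbf p_+;\mathbf p'_-)-C\delta^{1/4}\le d_0(\mathbf p;\mathbf p')\le d_0(\mathbf p_-;\mathbf p'_+)+C\delta^{1/4}.$$
The outer terms involve finitely many values of $d_0$. Result 1 and the continuity of $\mathcal L$ now give asymptotic equicontinuity, and hence the lemma. ∎

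### 3.2 The hypothesis of Theorem 3

A direct computation gives $\Phi(P(x,s))=(x,\,s+O(|x|S^{-1/2}))$. So $\Phi\circ P$ tends to the identity. In case (E), Lemma 6 therefore gives $d\Rightarrow\mathcal L$.

In case (G), put $\omega'=1+(\omega-1)/\varsigma$, which has mean and variance $1$. Since $\sigma=\varsigma\sigma_0$, path weights for $d$ are exactly the path weights for $d_0$, with $\omega'$ in place of the exponential variables.

Sakhanenko's theorem [Sa] couples an $m$-step random walk, with standardized i.i.d. increments having a finite $p$-th moment, to a Gaussian walk. The maximal difference of the two walks has $p$-th moment at most $Cm$. Apply it to $\omega'$ and to the exponential weights, using the same Gaussian walk, independently in each row.

Paths with endpoints in a given compact set lie in a rectangle with $O(n^{3/2})$ rows and $O(L^2/\sqrt n)$ columns. Each path meets each row in an interval. Hence the supremum over these paths of the difference of the two weights has expectation at most
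$$C\sigma_0^{-1}n^{3/2}(L^2/\sqrt n)^{1/p}\le Cn^{2-1/(2p)}L^{2/p-1}.$$
This tends to zero by (G). Thus $d\Rightarrow\mathcal L$ in both cases, and Theorem 3 gives $d^\circ\Rightarrow\mathcal L^\circ$.

### 3.3 From passage times to heights

Identify cells with their images under $\Phi$. Let $\mathbf p_\ell$ be the cell with coordinates $(\ell,b)=(\ell,h(\ell,0)+2)$. For a cell $\mathbf q$ above the initial profile, let $\mathsf T(\mathbf q)$ be the time when the height reaches it. It equals $\omega(\mathbf q)$ plus the larger of the times of the two predecessors of $\mathbf q$, with time $0$ for cells already reached initially. So $\mathsf T(\mathbf q)$ is the largest sum of $\omega$ along a path from some $\mathbf p_\ell$ to $\mathbf q$, both ends included.

We have $\bar t(\mathbf p_\ell)=-\sigma X(\ell/L,0)+1/v$, and $1/(v\sigma)\to0$. Put
$$Y(\mathbf q)=\max_\ell\big[X(\ell/L,0)+d^\circ(\mathbf p_\ell;\mathbf q)\big].$$
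Since the waiting times are nonnegative,
$$Y(\mathbf q)-o(1)\le\frac{\mathsf T(\mathbf q)-\bar t(\mathbf q)}\sigma\le Y(\mathbf q+\Phi(e_1))+o(1), \tag{3.4}$$
with deterministic errors.

Couple the systems so that $d^\circ\to\mathcal L^\circ$ almost surely, locally uniformly. We show that $Y$ converges in probability, locally uniformly on $\mathbb R\times(0,\infty)$, to
$$\mathcal H_f(\mathbf q):=\sup_{x\in\mathbb R}\big[f(x)+\mathcal L^\circ(x,0;\mathbf q)\big].$$

The oscillation of $h(\ell,0)-\kappa\ell$ is at most $2n$, and $\max X(\cdot,0)\to\max f$. By (3.1), $\bar t(\mathbf p_\ell)=O(L)$, so $\mathbf p_\ell=(\ell/L+O(1),\,o(1))$ uniformly in $\ell$. Wherever $X(\ell/L,0)$ stays bounded, we have the sharper estimate $\mathbf p_\ell=(\ell/L,0)+o(1)$.

Using the sequences along which $X(\cdot,0)$ converges to $f(x)$, we obtain
$$\liminf Y(\mathbf q_\nu)\ge\mathcal H_f(\mathbf q)\quad\text{whenever }\mathbf q_\nu\to\mathbf q. \tag{3.5}$$

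Fix a compact set of endpoints $\mathbf q$, and take $A$ large. Compare a maximizing $\ell$ in $Y(\mathbf q)$ with an index in $[0,L]$ that maximizes $X(\ell/L,0)$. On $\mathcal G(\delta)$, Lemma 5(a) gives $d^\circ(\mathbf p_\ell;\mathbf q)\ge-C_1\delta^{-3/4}$. Lemma 5(b) then gives $|\ell|/L\le R$ for some $R=R(A,\delta)$. So the event $E_\nu$ that all maximizers satisfy $|\ell|/L\le R$ has $\bar{\mathbb P}(E_\nu^c)\le C\delta$.

Along indices where $E_\nu$ holds, $d^\circ(\mathbf p_\ell;\mathbf q_\nu)$ is bounded at the maximizers. By (3.5), so is $X(\ell/L,0)$. Convergence in $\mathrm{UC}$ then gives
$$\limsup Y(\mathbf q_\nu)\le\max_{|x|\le R}\big[f(x)+\mathcal L^\circ(x,0;\mathbf q)\big].$$
The right side is continuous in $\mathbf q$ and at most $\mathcal H_f(\mathbf q)$. Combine this with (3.5) and let $\delta\to0$. It follows that $\mathcal H_f$ is almost surely finite and continuous, and that $Y\to\mathcal H_f$ as claimed.

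Given $(\gamma,\tau)$ and $x$, take $\ell,t$ as in the definition of $X$. Choose a cell $\mathbf q$ over $\ell$ with $x':=(t-\bar t(\mathbf q))/\sigma=x+O(n^{-1/2})$. Then $\mathbf q=(\gamma,\tau)+o(1)$, uniformly on compact sets of $(\gamma,\tau,x)$, and
$$X(\gamma,\tau)\le x'\iff\mathsf T(\mathbf q)\le t\iff\frac{\mathsf T(\mathbf q)-\bar t(\mathbf q)}\sigma\le x'.$$
With (3.4), this proves $X\Rightarrow\mathcal H_f$.

The law of $\mathcal H_f$ depends only on $f$. Every $f\in\mathrm{UC}$ is a limit of rescaled profiles with $\rho=1/2$, as one sees by first approximating $f$ by Lipschitz functions. Applying the result to such TASEPs identifies $\mathcal H_f$ with the periodic KPZ fixed point of [BLL].

For step data, $X(0,0)=0$ and $X(\ell/L,0)\le-c\sqrt n\,\mathrm{dist}(\ell/L,\mathbb Z)$. So $f$ is $0$ on $\mathbb Z$ and $-\infty$ elsewhere, and the limit distribution is $\mathbb F$.

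Finally, in case (E), $X(\gamma,\tau)$ takes values in a translate of $n^{-1/2}\mathbb Z$, while $\mathcal H_f(\gamma,\tau)$ has no atoms. So convergence forces $n\to\infty$. ∎

## 4. Proof of Theorem 2

This section is independent of §§2–3. Since $n\ge1/2$, we may assume that $n$ is large. Constants are uniform in $N$, $L$, the point of $\mathcal K$, and the variables $z_i$ below. A bound $O(R^{-\infty})$ means $O(R^{-D})$ for every fixed $D$, once $n$ is large in terms of $D$.

Put $x_0=\gamma_0=\tau_0=0$, and write $\Delta x_i=x_i-x_{i-1}$, and similarly for $\gamma$ and $\tau$. By compactness there are $c_0,R_0>0$ such that
$$\Delta x_i+\Delta\tau_i\,r^2\ge c_0\qquad(r\ge R_0,\ 1\le i\le m). \tag{4.1}$$

### 4.1 The exact formula

Put $\varepsilon=n^{-1/2}$, and relate the variables $w$ and $\xi$ by $w=-\rho+\rho\bar\rho\varepsilon\xi$. Define
$$\alpha=\frac{w+1}{\bar\rho}=1+\rho\varepsilon\xi,\qquad\beta=-\frac w\rho=1-\bar\rho\varepsilon\xi .$$

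We recall [BL, Theorem 4.6, Corollary 4.7 and §6.1]. For $0<|z|<1$, the set $|\alpha^M\beta^N|=|z|$ consists of two closed curves, one on each side of $\operatorname{Re}\xi=0$. The equation $\alpha^M\beta^N=z$ has a set $U_z$ of $M$ left roots and a set $V_z$ of $N$ right roots. Put
$$\mathsf l_z(w)=(w+1)^{-M}\prod_{w'\in U_z}(w-w'),\qquad\mathsf r_z(w)=w^{-N}\prod_{w'\in V_z}(w-w'),\qquad\Gamma(z,z')=\prod_{w\in V_z}\frac{\mathsf l_{z'}(0)}{\mathsf l_{z'}(w)} .$$
Let $H_z$ equal $\mathsf r_z$ on the left and $\mathsf l_z$ on the right, with $H_0=1$. Put $F_0=E_0=1$ and
$$F_i(w)=w^{\frac{b_i-\ell_i}2}(w+1)^{-\frac{b_i+\ell_i}2}e^{t_iw},\qquad E_i(z)=\prod_{w\in U_z}(-w)^{-\frac{b_i-\ell_i}2}\prod_{w\in V_z}(w+1)^{-\frac{b_i+\ell_i}2}e^{t_iw}.$$
At a lattice point,
$$P_{N,L}=\oint\cdots\oint\mathsf C\,\det(I+\mathsf A)\prod_{i=1}^m\frac{dz_i}{2\pi\mathrm iz_i}, \tag{4.2}$$
where we choose the contours $|z_i|=e^{-10i}$, and
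$$\mathsf C=\prod_{i=1}^m\frac{E_i(z_i)\Gamma(z_i,z_i)}{E_{i-1}(z_i)}\prod_{i=2}^m\frac{z_{i-1}}{(z_{i-1}-z_i)\Gamma(z_i,z_{i-1})}.$$

In the notation of [BL], $\mathsf A=\begin{pmatrix}0&K_1\\K_2&0\end{pmatrix}$. It is indexed by the roots for all of $z_1,\dots,z_m$. We say that a root for $z_i$ has *level* $i$. For $w$ of level $i$ and $w'$ of level $j$,
$$\mathsf A(w,w')=\mathsf c\;\frac{w(w+1)}{L(w+\rho)(w-w')}\;\frac{f_i(w)H_{z_i}(w)^2}{H_{z_{i'}}(w)H_{z_{j'}}(w')}. \tag{4.3}$$
Here $f_i=F_i/F_{i-1}$ on the left, $f_i=F_{i-1}/F_i$ on the right, and $z_0=z_{m+1}=0$. The indices $i'=i\pm1$, $j'=j\pm1$ and the choice of $\mathsf c\in\{0,\,1-z_{j'}/z_j\}$ depend only on the levels and sides of $w,w'$. Diagonal entries are zero.

Each term of the Fredholm series contains equally many left and right roots of each level [BL, Lemma 4.4]. So we may normalize each $F_i$ to equal $1$ at $\xi=0$. The requirement in [BL] that the (particle, time) pairs be distinct is removed by continuity in the $t_i$.

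### 4.2 Reduction to two small parameters

Define
$$Q(\xi)=\alpha\beta=1-a_1\xi-a_2\xi^2,\qquad a_1=\kappa\varepsilon,\quad a_2=1/L,\qquad\phi(\xi)=\int_0^\xi\frac{s\,ds}{Q(s)} .$$
We show that every ingredient of (4.2) depends on $(N,L)$ only through $Q$. Logarithmic differentiation and (1.1) give
$$\alpha^M\beta^N=e^{-\phi(\xi)},\qquad F_i=\exp\int_0^\xi\frac{x_i+\gamma_is-\tau_is^2}{Q(s)}\,ds. \tag{4.4}$$
Also,
$$\frac{w(w+1)}{L(w+\rho)(w-w')}=-\frac{Q(\xi)}{\xi(\xi-\xi')}. \tag{4.5}$$

For real $c,r$ we have $|\alpha(c+\mathrm ir)|^2=\alpha(c)^2+\rho^2\varepsilon^2r^2$, and similarly for $\beta$. Since $\max(\rho,\bar\rho)\ge1/2$ and $M,N\ge n$, it follows for $|c|\le2$ that
$$|e^{\phi(c+\mathrm ir)}|\le e^3\Big(1+\frac{r^2}{8n}\Big)^{-n/2}=O\big((1+|r|)^{-\infty}\big). \tag{4.6}$$
So all roots satisfy $|\operatorname{Re}\xi|>2$. On the strip $|\operatorname{Re}\xi|\le2$, the function $g_z=\log(1-ze^\phi)$ is analytic and rapidly decaying.

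We have $g_z=\log\mathsf l_z+\log\mathsf r_z$. The first term is analytic in the right half-plane, the second in the left half-plane, and both are $O(1/\xi)$ at infinity. With vertical lines oriented upward, Cauchy's formula gives
$$\log H_z(\xi)=-\operatorname{sgn}(\operatorname{Re}\xi)\int_{\mathrm i\mathbb R}\frac{g_z(s)}{s-\xi}\frac{ds}{2\pi\mathrm i}. \tag{4.7}$$

Let $G$ be analytic with at most linear growth in $\operatorname{Re}\xi\ge c$, where $c\in\{0,1\}$. The argument principle and an integration by parts give
$$\sum_{V_z}G-N\,G|_{w=0}=\int_{c+\mathrm i\mathbb R}G'(s)g_z(s)\frac{ds}{2\pi\mathrm i}.$$
The analogous formula for $\sum_{U_z}G-M\,G|_{w=-1}$ has the opposite sign. Applying these to the logarithms of the factors of $E_i$, and to $\log\mathsf l_{z'}$, we obtain
$$\log E_i(z)=\int_{\mathrm i\mathbb R}\frac{x_i+\gamma_is-\tau_is^2}{Q(s)}\,g_z(s)\frac{ds}{2\pi\mathrm i},\qquad\log\Gamma(z,z')=\int_{1+\mathrm i\mathbb R}\int_{\mathrm i\mathbb R}\frac{g_z(s)g_{z'}(s')}{(s-s')^2}\frac{ds'\,ds}{(2\pi\mathrm i)^2}. \tag{4.8}$$

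Note that $|Q|\ge1$ on $\mathrm i\mathbb R$. By (4.6), the integrals (4.8), and the integrals (4.7) at all roots, are bounded. Restricting them to imaginary parts in $[-R,R]$ changes them by $O(R^{-\infty})$.

### 4.3 Bounds at the roots, uniform in the density

The number of roots can be arbitrarily large compared with $n$. We therefore need bounds that are summable over all roots.

**Lemma 7.** *(a) Distinct roots $\xi,\xi'$, of any levels, satisfy $|\xi-\xi'|\ge c/|\xi|$. In particular, $O(r^4)$ roots have modulus at most $r$.*

*(b) At roots of level $i$, $f_i(\xi)=O(|\xi|^{-\infty})$.*

*Proof.* On the curves of level $i$,
$$|\alpha|^{\bar\rho}|\beta|^\rho=e^{-10i/L},\qquad\bar\rho\alpha+\rho\beta=1. \tag{4.9}$$

(a) If $|\beta|\le1$, then $|\alpha|\le1+2\rho/\bar\rho$, so $\bar\rho\log|\alpha|\le2\rho$. Hence $\log|\beta|\ge-2-10i/N\ge-3$. By symmetry, $|\alpha|,|\beta|\ge e^{-3}$ at every root $\xi$.

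On the disc $|s-\xi|\le1$ we thus have $|\phi'(s)|\le C|\xi|$ and $\phi'(s)/\phi'(\xi)=(s/\xi)(1+O(\varepsilon))$. This ratio has positive real part, because $|\xi|>2$. So a local branch of $\phi$ is injective on the disc.

If $\xi'\ne\xi$ is a root in the disc, then $\phi(\xi)-\phi(\xi')$ is either a nonzero multiple of $2\pi\mathrm i$ or has real part of modulus at least $10$. This proves (a).

(b) On either curve of level $i$, put $y=\log|\alpha/\beta|$ and $r=|\xi|$. By (4.9),
$$|\alpha|=e^{\rho y-10i/L},\qquad|\beta|=e^{-\bar\rho y-10i/L}.$$
If $y=0$, then $|\alpha|=|\beta|<1$, contradicting $\bar\rho\alpha+\rho\beta=1$. So $y$ has constant sign on each curve. The curves contain real points $\pm\sqrt{20i}+O(\varepsilon)$. At these points we see that $y<0$ on the left and $y>0$ on the right.

The identity $\bar\rho|\alpha|^2+\rho|\beta|^2=1+r^2/L$ expresses $r$ as a function of $y$. Differentiating it gives
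$$r\frac{dr}{dy}=n\big(|\alpha|^2-|\beta|^2\big)=\frac{2\operatorname{Re}\xi}\varepsilon-\kappa r^2 .$$
The middle expression has the sign of $y$. Therefore
$$0<\frac{dr}{d|y|}\le\frac{2+\varepsilon r}\varepsilon. \tag{4.10}$$

Along the curve, $d\phi=\xi\,d\xi/Q$ is purely imaginary, and $dy=\varepsilon\operatorname{Re}(d\phi/\xi)$. Hence $\operatorname{Re}(\xi\,d\phi)=-r^2dy/\varepsilon$. By (4.4), on both curves,
$$d\log|f_i|=-\varepsilon^{-1}(\Delta x_i+\Delta\tau_ir^2)\,d|y| .$$
So $\log|f_i|$ is a function of $r$ on each curve. By (4.1) and (4.10), its derivative is at most $-c_0/(2+\varepsilon r)$ for $r\ge R_0$.

Enlarge $R_0$ so that each curve meets $|\xi|\le R_0$, where $f_i$ is bounded. Integrating gives
$$|f_i(\xi)|\le C(1+\varepsilon r/2)^{-c_0/\varepsilon}.$$
By Bernoulli's inequality this is at most $C(1+c_0r/(2D))^{-D}$ once $c_0/\varepsilon\ge D$. ∎

For a matrix, put $\|\mathsf A\|=\sum_\xi\sup_{\xi'}|\mathsf A(\xi,\xi')|$. Hadamard's inequality gives
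$$|\det(I+\mathsf A)|\le\sum_{k\ge0}\frac{k^{k/2}}{k!}\|\mathsf A\|^k .$$
By Cauchy's estimate, the determinant is Lipschitz on bounded sets for this norm, with constants independent of the size of the matrix.

By (4.3), (4.5), (4.7) and Lemma 7, the row of $\mathsf A$ indexed by $\xi$ has supremum $O(|\xi|^{-\infty})$. So $\|\mathsf A\|\le C$. Setting to zero any collection of rows with $|\xi|>R/2$ changes the determinant by $O(R^{-\infty})$. This has the same effect as deleting those indices.

### 4.4 Analyticity and the expansion

Let $R$ be large. We now let $\mathbf a=(a_1,a_2)$ be *complex*, in the polydisc $\mathbb D_R=\{|a_1|,|a_2|\le R^{-10}\}$. For $|\xi|\le4R$ we have $Q=1+O(R^{-8})$. Hence
$$\zeta(\xi):=\xi\sqrt{2\phi(\xi)/\xi^2}=\xi+O(R^{-7}).$$
By Rouché's theorem, each $\zeta$ with $|\zeta|\le R$ has a unique preimage $\xi(\zeta)$ in $|\xi|<4R$. It is holomorphic in $\mathbf a$ and equals $\zeta+O(R^{-7})$.

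Define a truncated integrand $\mathcal I_R(\mathbf a)$ by the formula $\mathsf C\det(I+\mathsf A)$, using (4.4), (4.5), (4.7) and (4.8), with two changes:

* The line integrals are restricted to imaginary parts in $[-R,R]$.
* The indices of level $i$ are the points $\xi(\zeta)$ with $e^{-\zeta^2/2}=z_i$ and $|\zeta|\le R$.

This function does not otherwise involve $N$ or $L$.

The following bounds are uniform on $\mathbb D_R$. On the truncated lines, $g_z(s)=O(e^{-|\operatorname{Im}s|^2/2})$. An index $\zeta$ of level $i$ has $\operatorname{Re}\zeta^2=20i$, so $|\operatorname{Re}\zeta|\ge\max(4,|\zeta|/\sqrt2)$. By (4.4) and (4.1),
$$\log|f_i(\xi(\zeta))|=-|\operatorname{Re}\zeta|\Big(\Delta x_i+\tfrac13\Delta\tau_i\big(|\zeta|^2-40i\big)\Big)+O(1)\le C-c|\zeta| .$$
Distinct indices satisfy $\zeta'=-\zeta$ or $|\zeta^2-\zeta'^2|\ge4\pi$. So $|\xi(\zeta)-\xi(\zeta')|\ge c/|\zeta|$, and each row has supremum $O(e^{-c|\zeta|})$.

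Consequently $\mathcal I_R$ is holomorphic on $\mathbb D_R$, and
$$|\mathcal I_R|\le C\ \text{ on }\mathbb D_R,\qquad\mathcal I_{R'}-\mathcal I_R=O(R^{-\infty})\ \text{ on }\mathbb D_{R'}\quad(R\le R'\le2R). \tag{4.11}$$

Write $\mathcal I_R=\sum c_{jk}(R)a_1^ja_2^k$. Cauchy's estimates and (4.11) give $|c_{jk}(R)|\le CR^{10(j+k)}$. For fixed $j,k$ they also give $c_{jk}(R')-c_{jk}(R)=O(R^{-\infty})$. Summing over dyadic scales, we find limits $c_{jk}$ with
$$c_{jk}(R)=c_{jk}+O(R^{-\infty}).$$
Define $\mathbb F_{jk}=\oint\cdots\oint c_{jk}\prod_i dz_i/(2\pi\mathrm iz_i)$. The convergence is uniform on compact subsets of $\mathcal P$, so $\mathbb F_{jk}$ is continuous.

Return to the true values of $\mathbf a$, for which $|a_1|\le\varepsilon$ and $a_2\le\varepsilon^2$. Take $R=\varepsilon^{-1/20}$, so that $R^{-10}=\varepsilon^{1/2}$. The points $\xi(\zeta)$ are now true roots, and they include all roots with $|\xi|\le R/2$. By §§4.2–4.3,
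$$\mathsf C\det(I+\mathsf A)=\mathcal I_R(\mathbf a)+O(\varepsilon^K).$$

The Taylor terms with $j+k\ge2K$ contribute at most $C\sum_{l\ge2K}(l+1)\varepsilon^{l/2}=O(\varepsilon^K)$. In the finitely many remaining terms, we may replace $c_{jk}(R)$ by $c_{jk}$ at a cost $O(\varepsilon^K)$. Those with $j+2k\ge K$ are themselves $O(\varepsilon^K)$. Integrating in (4.2) proves (1.2).

### 4.5 The rate

Differentiating $\mathcal I_R(0)$ in $x_i$ or $\gamma_i$ only inserts factors $O(|\zeta|^2)$ in the rows and $O(1+|s|)$ in the integrals. So these derivatives are bounded uniformly in $R$. Thus $\mathbb F_{00}$ is locally Lipschitz in $(\mathbf x,\boldsymbol\gamma)$, uniformly on compact subsets of $\mathcal P$.

Any point of $\mathcal K$ can be moved to a lattice point without changing $P_{N,L}$. This changes each $\gamma_j$ by at most $1/L$ and each $x_j$ by at most $n^{-1/2}$. For large $n$ the new point stays in a fixed compact subset of $\mathcal P$. So (1.2) with $K=1$ gives
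$$\sup_{\mathcal K}|P_{N,L}-\mathbb F_{00}|\le Cn^{-1/2}.$$
Taking $\rho=1/2$ and comparing with [BL, Theorem 2.1] shows that $\mathbb F_{00}=\mathbb F$.

For optimality, take $m=1$ and fix $(\gamma,\tau)$. Choose a compact interval on which the continuous distribution function $\mathbb F$ increases by at least $1/2$. For large $n$, the variable $X(\gamma,\tau)$ lies in this interval with probability at least $1/4$, and it takes only $O(\sqrt n)$ values there. So it has an atom of mass at least $cn^{-1/2}$. At or just below that atom, $|P_{N,L}-\mathbb F|\ge cn^{-1/2}/3$. ∎
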